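# Super-rough or sublinear: the two depinning classes of an elastic line beyond perturbation theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** The functional renormalization group (FRG) predicts two universality classes at depinning. For an elastic line we prove that they are distinct and lie on opposite sides of $\zeta=1$. With harmonic elasticity, the width at threshold grows at least as $L^{1+\delta}$. The 1-loop value $\zeta=1$ therefore fails, in the direction indicated by the 2-loop calculation. We then add a quartic elastic term to the lattice model. However small its coefficient, the width grows at most as $L^{1-\delta}$, and the critical force depends on the tilt. This establishes the effect of the generated KPZ term in the strong-coupling regime. No expansion, scaling hypothesis or special disorder distribution is used.

## 1 Introduction

Pull an elastic line through a random medium, with a force just too weak to set it in motion. How rough is it? The FRG, reviewed by Wiese [1], answers with an expansion in $\epsilon=4-d$. At 1-loop order the roughness exponent is $\zeta=\epsilon/3$, a value once conjectured to be exact [2]. The cusp of the disorder correlator produces a positive correction at two loops [3], and the series is known to three loops [4]. For a line, however, $\epsilon=3$, and even the sign of the deviation is uncontrolled. Simulations give $\zeta\approx1.25$ [5].

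With anharmonic elasticity, simulations give $\zeta\approx0.63$ instead [6], and the critical force is expected to depend on the tilt [7]. The FRG attributes this to a KPZ term generated by the cusp, but its flow runs away to strong coupling [8]. That regime is left open in [1]. A later 1-loop scheme has a fixed point, but no small parameter [9].

| | 1 loop | 2 loops | simulation | proved here |
|---|---|---|---|---|
| harmonic | $1$ | $1.43$ | $1.25$ | $\zeta>1$ |
| anharmonic | runaway [8] | | $0.63$ | $\zeta<1$ |

The closest rigorous results known to me are these. Pinned configurations exist at small force [10]. In equilibrium, random-field disorder gives $\zeta=1$ exactly [11]. Critical oriented percolation has a width between $L^{2/5}$ and $L^{1-\delta}$ [12]. For specially chosen couplings and disorder, an anharmonic line can be mapped onto such a percolation model [13].

Several ideas below are borrowed. Lemma 3 follows the construction of [10]. Section 6 was suggested by the use of rare peaks in Junk and Lacoin's work on directed polymers [14]. Section 10 is a quantitative version of Durrett's argument for the critical edge speed [15], adapted to paths that cannot be freely joined where they cross.

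## 2 Model, observables and results

The line has integer heights $u(x)$, $x\in\mathbb Z$. Each bond of slope $g$ has energy $\frac12g^2+c_4g^4$, with $c_4\ge0$, and transmits the force
$$\varphi(g)=g+4c_4g^3 .$$
The pinning thresholds $\eta(x,u)$ are independent and identically distributed. Their density is bounded, positive on $(0,W)$ and zero elsewhere. We assume $W>\varphi(1)$, so that the disorder can bend the line.

A *path* is a height function on an interval of columns. It is *stable* at driving force $f$ if, at every interior column,
$$\varphi\big(u(x+1)-u(x)\big)-\varphi\big(u(x)-u(x-1)\big)+f\le\eta(x,u(x)).\tag{1}$$
Let $f_c(s)$ be the supremum of the forces for which there is almost surely a stable path on $\mathbb Z$ with $u(x)\ge sx$. Write $f_c=f_c(0)$.

A strip $[0,L]\times[0,h]$ is *crossed* if it contains a stable path on $[0,L]$. The width at threshold is
$$w(L)=\inf\{h:\ [0,L]\times[0,h]\text{ is crossed at }f_c\text{ with probability}\ge\tfrac12\}.$$
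One expects $w(L)\sim L^\zeta$, but we do not assume this. The positive constants $c,C,\delta,\gamma$ may depend on the model.

**Theorem 1.** *For large $L$,*
$$w(L)\ge cL^{1+\delta}\quad\text{if }c_4=0,\qquad\qquad w(L)\le CL^{1-\delta}\quad\text{if }c_4>0 .$$

The two classes also differ in the infinite system below threshold.

**Theorem 2.** *Let $f=f_c-\mu$, with $\mu>0$ small.*

*(a) If $c_4=0$, then almost surely every stable path on $\mathbb Z$ satisfies*
$$\liminf_{N\to\infty}\frac1N\sum_{x=0}^{N-1}|u(x+1)-u(x)|\ge c\mu^{-\gamma}.$$
*Moreover $f_c(s)=f_c$ for integer $s$.*

*(b) If $c_4>0$, the slopes of stable paths $u\ge0$ on $\mathbb Z$ are bounded uniformly in $\mu$. Moreover $f_c(s)\le f_c-c|s|^{1/\gamma}$ for $|s|\le1$.*

The harmonic bound also holds for continuous heights.

**Theorem 3.** *Let $c_4=0$ and $u(x)\in\mathbb R$. Let the $\eta(x,\cdot)$ be independent copies of a continuous stationary process which is positively associated, independent at distances larger than $1$, and unbounded above. If $f_c$ is finite, then $w(L)\ge cL^{1+\delta}$ for large $L$.*

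Examples are white noise and a Poisson process, each convolved with a smooth non-negative bump supported in an interval of length $1$.

## 3 Gluing pinned paths

We use three elementary facts. Stability is an increasing event in $\eta$, so Harris' inequality (positive correlation of increasing events) applies. The model is symmetric under $x\to-x$. Finally, the left side of (1) increases with $u(x\pm1)$, which gives the following.

**Lemma 1 (gluing).** *Let $u$ be stable on $[x_0,x_2]$ and $v$ on $[x_1,x_3]$, where $x_0\le x_1<x_2\le x_3$. If $u(x_1)\le v(x_1)$ and $u(x_2)\ge v(x_2)$, their minimum is stable on $[x_0,x_3]$.*

Here each path counts as $+\infty$ outside its domain.

*Proof.* At each interior column, the minimum is attained by a path for which this column is interior. Lowering the two neighbors preserves (1). ∎

Concave corners thus cost nothing. All the difficulty lies in the convex ones.

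**Lemma 2 (stacking).** *If a strip of length $L$ and height $h$ is crossed with probability $p$, then a strip of height $r(h+2)-2$ is crossed with probability at least $1-(1-p)^r$. In particular, at $f_c$ we have $p\le(\ln2)/r$ whenever $r(h+2)\le w(L)$.*

*Proof.* The larger strip contains $r$ independent copies of the smaller one. ∎

A *valley* of size $(X,Y)$, with $Y\ge10$, is a stable path on $[-X,X]$ that stays within $Y/10$ of $Y|x|/X$.

**Lemma 3.** *There is an absolute constant $\epsilon_0>0$ such that, if a valley of some given size exists at force $f$ with probability larger than $1-\epsilon_0$, then $f<f_c$.*

*Proof.* The event involves finitely many thresholds, so its probability still exceeds $1-\epsilon_0$ at some $f'>f$. Call $(i,j)\in\mathbb Z^2$ good if the event occurs at $f'$ after translation by $(iX,j\lfloor Y/2\rfloor)$. Blocks with $|i-i'|\ge2$ or $|j-j'|\ge4$ are independent.

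A field of fixed finite range whose density is close to $1$ dominates an independent field of density close to $1$ [16]. The latter almost surely contains a sequence of good sites $(i,j(i))_{i\in\mathbb Z}$ with $j(i)\ge1$ and $|j(i+1)-j(i)|\le1$ [17].

Along this sequence, each valley ends above the centers of its two neighbors. The minimum of all these valleys is therefore stable at $f'$, and it is non-negative. ∎

**Lemma 4.** $0<f_c<W-\varphi(1)$.

*Proof.* At $f=0$ straight paths are stable. Two adjacent sites with $\eta\ge\varphi(1)$ allow the slopes $-1,0,1$ in succession. For large $X=Y$ such a pair exists near the origin with high probability, so Lemma 3 gives $f_c>0$.

Now take $f=W-\varphi(1)-\epsilon$, with $\epsilon$ small. The slope can increase by at most $1$, and only where $\eta\ge W-\epsilon$. It must decrease where $\eta<f$. Summing over the allowed next slopes $g'$ and averaging over disorder,
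$$\overline{\sum\nolimits_{g'}e^{\theta(g'-g)}}\le C\epsilon e^\theta+P(\eta\ge f)+\frac1{e^\theta-1}.$$
This is less than $1$ if we take first $\theta$ large and then $\epsilon$ small. Columns are independent, so the sum of $e^{\theta g}$ over all stable continuations of a given first bond decays exponentially in mean. Hence the slope of every stable half-line tends to $-\infty$, and $f_c\le f$. ∎

## 4 Coarse graining the harmonic line

In Sections 4–7 we take $c_4=0$ and $f=f_c$. The strategy is to suppose that $w(L)/L$ stays bounded over a very long range of scales, and to ask what it then costs the line to increase its slope.

Measure columns in units of an integer $\ell$, and heights in units of a positive multiple $\xi$ of $\ell$. Call the rescaled column $t$. The law of the stable paths is invariant under integer translations of $t$, and under $u\to u+y+gt$ for integers $y,g$. This is the statistical tilt symmetry.

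Consider a sequence of units $(\ell_j,\xi_j)$ with the following property, for some integer $C_0$.

**(F)** *For every integer $m\ge1$ and all large $j$, the rescaled strip $[0,m]\times[0,C_0m]$ is crossed with probability at least $\frac12$.*

We pass to a subsequence along which the probabilities of the countably many events below converge, and write $P$ for the limit. Independence, Harris' inequality and finite union bounds survive this limit.

A *segment* $S=(t,y,g)\in\mathbb Z^3$ joins $(t,y)$ to $(t+1,y+g)$.

- A path *enters through* $S$ if it starts at $t$, with $u(t)\ge y$ and $u(t+1)\le y+g$.
- It *exits through* $S'=(t',y',g')$ if it ends at $t'+1$, with $u(t')\le y'$ and $u(t'+1)\ge y'+g'$.

For $t'>t$, the *link* $S\to S'$ of width $B\in\mathbb N$ is the event that some stable path does both, while staying within $B$ of the line containing $S$. Its *gain* is $g'-g$. By Lemma 1, links $S\to S'$ and $S'\to S''$ combine into a link $S\to S''$ of finite width.

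Conversely, let $u$ be stable and put $c_t=u(t+1)-u(t)$. It enters through the segment with end heights $\lfloor u(t)\rfloor,\lceil u(t+1)\rceil$. It exits through the one with end heights $\lceil u(t')\rceil,\lfloor u(t'+1)\rfloor$. It thus realizes a link with
$$\text{gain}>c_{t'}-c_t-4 .\tag{2}$$

The cost of gaining slope is
$$\kappa=\inf\Big\{-\frac{\ln P(\text{link})}{a}:\ \text{links of gain }a\ge1\Big\}\in[0,\infty].$$
For finite $\kappa$, every link of gain $a\ge1$ has probability at most $e^{-\kappa a}$.

Suppose a given link has gain $a_0$ and probability at least $e^{-\kappa'a_0}$. Repeating it gives, for each multiple $a$ of $a_0$, a link which we call a *tower*. It has gain $a$, length $O(a)$ and width $O(a^2)$. By Harris' inequality its probability is at least $e^{-\kappa'a}$.

**Proposition 1.** *Under (F), $\kappa=\infty$. That is, every link of positive gain has limiting probability zero.*

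The next two sections prove this.

## 5 Why can slope not be cheap?

We show that $\kappa\ge10^{-4}/C_1$, where $C_1=C_0+2$. Otherwise a tower can be extended to a valley, and the line is pinned beyond $f_c$.

First we extend a unit segment to length $n=2^J$, losing only $O(J)$ in slope. Suppose we have a segment of length $m$ and slope $g$ over $[t,t+m]$. For $i\ge1$, consider the strip over $[t,t+3m]$ of height $h=6iC_1m$ and slope $g-h/m$ whose lower edge passes through the left end of the segment. Its upper edge then passes through the right end.

By (F), tilt symmetry and stacking, this strip fails to be crossed with probability at most $4^{-i}$. Take the least successful $i$. The crossing path enters through our segment. It exits through the segment joining the upper edge at $t+m$ to the lower edge at $t+3m$, which has length $2m$ and slope $g-9iC_1$.

Repeat this $J$ times, with indices $i_0,\dots,i_{J-1}$, and glue the paths. We call the result a *fan*.

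A prescribed sequence of indices determines all the strips, and requires attempt $i_q-1$ to fail at stage $q$ whenever $i_q>1$. Stages of equal parity use disjoint columns. The sequence therefore has probability at most $2^{-\sum_q(i_q-1)}$, and
$$P\Big(\sum_q(i_q-1)\ge10J\Big)\le2^{-5J}\big(1-2^{-1/2}\big)^{-J}\le n^{-3}.\tag{3}$$
Outside this event, the fan loses at most $99C_1J$ in slope, and its strips have height at most $66C_1Jn$. Fans going to the left are obtained by reflection.

Now suppose $\kappa<10^{-4}/C_1$. There are then towers of even gain $a=4000C_1J+O(1)$ and probability at least $cn^{-0.6}$. Give them entry slope $-a/2$, and start them at $t=0$ at heights between $0$ and $n$. This allows $cn/J^2$ independent attempts, so one succeeds with probability tending to $1$.

By (3), the left and right fans at all these positions succeed simultaneously, again with probability tending to $1$. Gluing gives a stable path on $[-n,n]$ within $200C_1Jn\le an/20$ of $\frac a2|t|$. This is a valley. Taking first $J$ and then $j$ large contradicts Lemma 3.

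## 6 Why can it not be expensive either?

Suppose $0<\kappa<\infty$. Long flat paths offer many places at which to insert a tower, and this freedom will beat the optimal cost $\kappa$. Constants may now depend on $\kappa$, and $n$ is large.

**Flat pieces are abundant.** By (F), the strip $[0,4n^2]\times[0,4C_0n^2]$ is crossed with probability at least $\frac12$. It contains $O(n^{12})$ pairs of segments. With probability $1-o(1)$, none of them forms a link of width $n^5$ and gain at least $13\kappa^{-1}\ln n$.

Any crossing has a chord slope $c_t\le4C_0$ in its first quarter, and one $\ge-4C_0$ in its last quarter. Hence, by (2), with probability at least $\frac14$ there is a crossing with
$$|c_t|\le A-2\quad\text{for }n^2\le t<3n^2,\qquad A:=13\kappa^{-1}\ln n+4C_0+6 .$$

For $n\le m\le2n$, a *free step* of length $m$ is a link $(0,0,0)\to(m,y,g)$ of width $n^5$, with $|g|\le2A$ and $|y|\le5An$. We use the same name for its translates and tilts. Define
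$$Z_m=\sum_{y,g}P\big((0,0,0)\to(m,y,g)\big)\,e^{\kappa g},$$
where the sum runs over free steps.

Cut the crossing into $r=\lfloor n^2/(m+1)\rfloor$ pieces, starting at $t_i=n^2+o+i(m+1)$, with an offset $0\le o\le m$. Each piece realizes a free step, and different pieces use disjoint columns.

The sum of $c_{t_i+m}-c_{t_i}$ over all $i$ and $o$ telescopes, and is at least $-2Am$. By (2), for some offset the gains therefore add up to at least $-2A-4r$. Given the exit segment of one piece, the entry segment of the next has a known starting height and at most $2A+1$ possible slopes. A union bound gives
$$\tfrac14\le Cn^3\,e^{\kappa(2A+4r)}\big[(2A+1)Z_m\big]^r .$$
Since $r\ge n/3$, it follows that
$$Z_m\ge c/\ln n\qquad(n\le m\le2n).\tag{4}$$

**Inserting towers.** Fix a link whose cost per unit gain is at most $\kappa+\kappa/160$. Build from it a tower of gain $a=40\kappa^{-1}\ln n+O(1)$. Its probability $p_T$ satisfies
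$$cn^{-1/4}\le p_T\,e^{\kappa a}\le1 .$$

A *chain* $z$ starts from $(0,0,0)$ and consists of eight repetitions of a free step followed by this tower. Let $E_z$ be the event that all sixteen links occur, and let $G(z)$ be their total gain. Consider
$$Q=\sum_zP(E_z)\,e^{\kappa G(z)} .$$
Harris' inequality and (4) give
$$Q\ge\Big(p_Te^{\kappa a}\sum_{m=n}^{2n}Z_m\Big)^8\ge\frac{c\,n^6}{(\ln n)^8}.\tag{5}$$

We now bound $Q$ from above. There are at most $n^{24}$ chains. Their segments have $t=O(n)$, slope $O(\ln n)$ and height $O(n\ln n)$, which leaves at most $n^3$ possible positions.

A tower at such a position lies in a rectangle of size $O(\ln n)\times O(\ln^2n)$. Call two positions *separated* if these rectangles are at distance larger than $1$. Towers at mutually separated positions are independent. Each position fails to be separated from only $O(\ln^4n)$ others.

The probability that towers occur at sixteen mutually separated positions is at most $(n^3e^{-\kappa a})^{16}$. This event contributes to $Q$ at most
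$$n^{24}e^{8\kappa(a+2A)}(n^3e^{-\kappa a})^{16}=\big(n^9e^{2\kappa A-\kappa a}\big)^8\le1 .$$

On the complementary event only $O(\ln^4n)$ towers occur. A chain is determined by the positions of its towers, so only $O(\ln^{32}n)$ chains occur. Each realizes a link from $(0,0,0)$ to one of at most $n^3$ final segments, with positive gain $G$ and a common finite width. Such a link has probability at most $e^{-\kappa G}$. Therefore
$$Q\le1+Cn^3\ln^{32}n .$$
This contradicts (5), and proves Proposition 1. ∎

## 7 Super-roughness

Put $\sigma(L)=w(L)/L$, which is finite by Lemmas 2 and 4.

First, $\sigma$ is unbounded along powers of two. Otherwise (F) holds with $\ell=\xi=1$. But the path with heights $0,0,1$ realizes a link of gain $1$, and it is stable with positive probability by Lemma 4. This contradicts Proposition 1.

Let $L_1$ be the first power of two with $\sigma\ge1$. Let $L_{i+1}$ be the first with $\sigma>2\sigma(L_i)$. We show that $L_{i+1}/L_i$ is bounded. Since $w$ is non-decreasing, this gives $w(L)\ge cL^{1+\delta}$.

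Suppose that the ratios diverge along a subsequence. Along it, choose
$$k=2^{10},\qquad\ell=L_i/k,\qquad\xi=\ell\lfloor\sigma(L_i)/k\rfloor .$$
All powers of two below $L_{i+1}$ have $\sigma\le2\sigma(L_i)$, so (F) holds with $C_0=5k$. Also $w(L_i)\ge k^2\xi$. By Lemma 2, in rescaled units,
$$P(\text{a strip of length }k\text{ and height }48k\text{ is crossed})\le\frac{\ln2}{21}<\frac1{30}.\tag{6}$$
We show that a line which cannot gain slope must cross many such strips in a row.

Take a crossing of $[0,4n]\times[0,4C_0n]$. By Proposition 1 and (2), with limiting probability $1$ every such crossing has $c_{t'}<c_t+4$ for all $t<t'$. As in Section 6, $|c_t|\le4C_0+4$ on the middle half. The integer part of the running minimum of $c_t$ takes boundedly many values there. Hence there is a stretch of $cn$ consecutive chord slopes lying in $[g_0,g_0+5)$, for some integer $g_0$.

It remains to control the path between integer values of $t$. Suppose it enters through a segment $S$ at $t-1$, and measure heights from the line containing $S$. Suppose also that, for some integer $z$,
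$$u(s_1)\le z,\qquad u(s_2)\ge z+4C_0+1,\qquad t\le s_1<s_2\le t+1 .\tag{7}$$
Let $v$ cross the strip $z+(2C_0+1)(s-t)+[0,2C_0]$ over $s\in[t,t+2]$. Such a $v$ exists with probability at least $\frac12$.

Then $u(s_1)\le v(s_1)$ and $u(s_2)\ge v(s_2)$, so we may glue $u$ to $v$. The result exits through a segment of relative slope $1$. By Harris' inequality and Proposition 1, a rise (7) has limiting probability zero. Only finitely many $S$ and $z$ are relevant at fixed $n$.

Consequently, on the stretch with its first cell removed, $\hat u(s)=u(s)-g_0s$ satisfies
$$\hat u(t+1)-20k-9\le\hat u(s)\le\hat u(t)+20k+9\qquad(t\le s\le t+1).$$
Divide the stretch into blocks of $k$ cells, and record $\lfloor\hat u/k\rfloor$ at the start of each block. Given this value, the block crosses a specified strip of height $48k$, and the next value has at most six possibilities.

Different blocks are independent. By (6), the probability of such a stretch is at most $Cn^2\,5^{-cn}$. For large $n$ this contradicts (F), and the harmonic half of Theorem 1 follows. ∎

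**Proof of Theorem 3.** Only two inputs change.

In Lemma 3, subtracting $(f'-f)x^2/2$ from a path turns stability at $f$ into stability at $f'$, in a shifted disorder of the same law. For small $f'-f$, the tolerance grows from $Y/10$ to at most $Y/5$, for which the construction still works.

At the start of this section, unboundedness of $\eta$ replaces Lemma 4. All regions that were treated as independent lie in different columns or are more than $1$ apart. ∎

**Proof of Theorem 2(a).** Tilt symmetry gives $f_c(s)=f_c$ for integer $s$.

For the slopes, put $\ell=\lfloor\mu^{-1/(2+\delta)}\rfloor$ and $h=\lfloor\epsilon\ell^{1+\delta}\rfloor$. At $f_c$, a strip of size $\ell\times5h$ is crossed with probability at most $C\epsilon$, by Theorem 1 and Lemma 2. Lowering the force by $\mu$ adds at most $C\mu\ell h\le C\epsilon$.

Suppose a path has total variation at most $Nh$ over $N$ blocks of length $\ell$. Then at least half of the blocks have variation at most $2h$. Given the starting height, there are at most $C^N$ choices for these blocks and for the sequence $\lfloor u(i\ell)/h\rfloor$. The probability that such a stable path exists is thus at most $C^N(C\epsilon)^{N/2}$.

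For small $\epsilon$ this is summable. By the Borel–Cantelli lemma, the mean absolute slope is at least $h/\ell\ge c\mu^{-\delta/(2+\delta)}$. ∎

## 8 Anharmonic elasticity

Now let $c_4>0$. The force needed to raise the slope by one,
$$D(g)=\varphi(g+1)-\varphi(g)=D(-g-1),$$
increases strictly to infinity for $g\ge0$. Let $K_0$ be the largest integer with $D(K_0-1)<W-f_c$. By Lemma 4, $K_0\ge1$. Put $K=K_0+1$.

For $f$ close to $f_c$, a slope larger than $K$ cannot be reached from a smaller one. It must therefore persist all the way to the left. Similarly, a slope smaller than $-K$ persists to the right. Both are impossible for a path $u\ge sx$ with $|s|\le1$. This proves the first statement of Theorem 2(b).

From now on all paths have slopes in $[-K,K]$. Call a path *tame* if its slopes lie in $[-K_0,K_0]$. At $f_c$, almost surely, a stable path can have slope $K$ only on an initial straight piece, and slope $-K$ only on a final one.

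Let $M_n$ be the largest height reached by a stable path within the columns $[0,n]$ that starts, in any column, at height at most $0$. Then $1\le M_n\le Kn$. Cutting at column $n$ gives
$$M_{n+m}\le M_n+M_m',\tag{8}$$
where $M'_m$ is an independent copy of $M_m$. The event $M_n\ge h$ says that a horizontal strip of height $h$ is traversed upwards. Downward traversals have the same probability.

At $f_c$, set $b_n=\big(\overline{M_n^2}\big)^{1/2}$. By (8), $b_n$ is subadditive.

**Proposition 2.** $b_n\le Cn^{1-\delta}$.

If this failed, steep paths would run both up and down with high probability. To make a valley out of them, we must round the convex corner where they meet.

## 9 Rounding a corner

Call a path *admissible* at $x$ if its left and right slopes satisfy $\varphi(g_+)-\varphi(g_-)<W-f_c$. Stable paths are almost surely admissible. Raising the slope by one within $[-K_0,K_0]$ is admissible.

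Call a site *strong* if its threshold stabilizes every admissible pair of slopes in $[-K_0,K_0]$. There are finitely many such pairs, so a site is strong with some probability $p_*>0$.

**Lemma 5.** *Let $U$ be tame, and admissible except possibly at $x_*-1$ and $x_*$. There is a tame admissible path $V\ge U$ with $V=U$ for $|x-x_*|\ge4K_0$.*

*Proof.* Tame admissible paths are closed under minima, and large constants are among them. Let $V$ be the least one above $U$, and let $I$ be a component of $\{V>U\}$. Then $I$ contains $x_*-1$ or $x_*$, since otherwise we could lower $V$ to $U$ on $I$.

Minimality has three further consequences.

1. $V$ is convex on $I$. A strictly concave site could be lowered by one.
2. No step inside $I$ has slope $K_0$. After such a step, convexity would keep the slope at $K_0$, and $V-U$ could not decrease. Then $I$ would extend to the right end, and the whole remaining part could be lowered by one. Slope $-K_0$ is excluded by symmetry.
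3. No three consecutive steps inside $I$ have the same slope $g$. Lowering the two middle sites would give the admissible slopes $g-1,g,g+1$.

Thus $I$ contains at most $2(2K_0-1)$ steps, and the claim follows. ∎

## 10 Sublinear roughness

**Proof of Proposition 2.** It suffices to find $k$ and $\epsilon>0$ such that $b_{kn}\le(k-\epsilon)b_n$ for all $n$. Suppose there are none. Then there is a sequence $n=n_j$ with $b_{jn}\ge(j-1/j)b_n$. Write $b=b_n$. Subadditivity gives $b_{kn}/b\to k$ for each fixed $k$.

By (8), $M_{kn}\le\Sigma_k$, where $\Sigma_k$ is a sum of $k$ independent copies of $M_n$. We have
$$\overline{\Sigma_k^2}=kb^2+k(k-1)\,\overline{M_n}^{\,2}.$$
Hence $\overline{M_n}/b\to1$, and $M_n/b\to1$ in mean square. Since $\overline{(\Sigma_k-M_{kn})^2}\le\overline{\Sigma_k^2}-b_{kn}^2=o(b^2)$, it follows that
$$M_{kn}/b\to k\quad\text{in probability, for every }k.\tag{9}$$

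*Steep corridors are crossed.* By (9), with probability tending to $1$ some path climbs from height at most $0$ to height at least $(k-1)b$ within $[0,kn]$.

Apply (9) also to the initial and final parts of this interval. For $in\le x\le(i+1)n$ in the domain of the path, it gives
$$(i-3)b<u(x)<(i+2)b .$$
The path therefore covers $[3n,(k-3)n]$ and stays within $4b$ of $bx/n$.

It can be made tame by discarding a quarter at each end. Indeed, a straight stable piece of that length at either end has probability at most $Cn\,P(\eta\ge f_c)^{ckn}$. Since $f_c>0$, this is small for large $k$, uniformly in $n$.

As $k$ is arbitrary, we obtain the following. Any corridor of half-width $5b$ around a line of slope $\pm b/n$, whose length is a fixed multiple of $n$, has a tame stable crossing with probability tending to $1$.

*Building a valley.* Over $[-kn,kn]$, take one descending corridor around $-bx/n$. Take also $r$ ascending corridors around $b(x/n-iH)$, for $i=1,\dots,r$. Here $H$ is a large constant depending only on $K$, and $k\gg rH$. Condition on their lowest tame stable crossings $A,B_1,\dots,B_r$.

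What does this conditioning reveal? A path $\Gamma$ is the lowest crossing of its corridor if it is stable and no other tame crossing below it is stable. A lower path is automatically stable wherever it touches $\Gamma$. The conditioning therefore imposes only lower bounds on the thresholds along $\Gamma$, together with a condition on the sites of the corridor strictly below $\Gamma$.

Suppose that $A(x_1)\le B_i(x_1)$ and $A(x_2)\ge B_i(x_2)$ for some $x_1<x_2$. Then Lemma 1 joins the left part of $A$ to the right part of $B_i$.

Otherwise there is a column $x_*$ with $A>B_i$ to its left and $A\le B_i$ from $x_*$ on. Apply Lemma 5 to $U=\max(A,B_i)$. The resulting path $V$ is stable if its $8K_0+1$ sites with $|x-x_*|\le4K_0$ are strong.

These sites lie on or above both $A$ and $B_i$. They are within $O(K^2)$ of the $i$-th corridor, so for large $H$ they avoid the other ascending corridors and the sites used for other $i$. The $r$ attempts are thus conditionally independent, and each succeeds with probability at least $p_*^{8K_0+1}$.

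In either case, a success gives a stable path within $(rH+CK^2)b$ of $b|x|/n$. This is a valley when $k$ is large. Taking $r$, then $k$, then $j$ large contradicts Lemma 3. ∎

**Proof of Theorem 1 for $c_4>0$.** Now put $b=\lceil b_n\rceil$. Let $\pi_i$ be the probability that some stable path on $[0,n]$ starts in $[0,b)$ and ends in $[ib,(i+1)b)$.

Let $p$ be the crossing probability of a strip of size $n\times41b$. Chebyshev's inequality for $M_n$ gives
$$\pi_i\le(|i|-1)^{-2}\quad(|i|\ge2),\qquad\qquad\pi_i\le\tfrac2{400}+p\quad(\text{all }i).$$
Use the first bound for $|i|>20$ and the second for the other $i$. If $p\le1/100$, then $\sum_i\pi_i<1$.

This is a finite sum of continuous functions of $f$, so the inequality persists slightly below $f_c$. A union bound over successive blocks then excludes infinite stable paths with slopes in $[-K,K]$. This contradicts the definition of $f_c$ and Section 8.

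Hence $p>1/100$. Lemma 2 and Proposition 2 give $w(n)\le Cb_n\le Cn^{1-\delta}$. ∎

## 11 The KPZ term

In the field theory, the KPZ term shows up as a dependence of the critical force on the tilt. We can now bound this dependence directly.

**Proof of Theorem 2(b).** Suppose that at $f=f_c-\mu$ there is a stable path $u\ge sx$, with $0<s\le1$. Its slopes lie in $[-K,K]$. By (8) and the law of large numbers,
$$sn\le\overline{M_n(f)}\quad\text{for every }n .$$

The variable $M_n$ depends on $O(n^2)$ thresholds. At each site, lowering the force by $\mu$ changes the set of stable slope pairs with probability $O(\mu)$. Since $M_n\le Kn$,
$$\overline{M_n(f)}\le b_n+Cn^3\mu .$$
Thus $s\le Cn^{-\delta}+Cn^2\mu$. Choosing $n\approx\mu^{-1/(2+\delta)}$ gives $s\le C\mu^{\delta/(2+\delta)}$.

Negative tilts follow by reflection. This is the claimed bound, with $\gamma=\delta/(2+\delta)$. ∎

## 12 Perspectives

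For a line, the two qualitative conclusions of the non-analytic field theory hold without any expansion. Harmonic depinning is rougher than equilibrium, and an arbitrarily weak anharmonicity changes the universality class.

The results have definite limits. The exponent $\delta$ comes from an argument by contradiction and is not explicit, so the conjecture $\zeta=5/4$ [18] remains open. The anharmonic statements use integer heights, which bound the slopes and make the cost of rounding a corner uniform. For continuous heights only the harmonic bound is proved. Nor have we shown that the anharmonic exponent equals that of directed percolation. Finally, joining paths end to end is special to $d=1$, and surfaces will need a different construction.
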